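\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ol}{\overline}
\let\<\langle
\let\>\rangle
\let\phi\varphi
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Spin}{Spin}
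\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\Re}{\operatorname{Re}}

\title{Persistence of parallel spinors under desingularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is a long-standing problem whether a closed Ricci-flat manifold can have generic holonomy. No such metric exists near a smooth metric with a parallel spinor, and the natural next place to look is near a singular one. For large classes of singular spaces with parallel spinors we prove that every nearby closed manifold with non-negative scalar curvature and a compatible spin structure has the same number of parallel spinors. For holonomy $\Spin(7)$, $\Sp(k)$ or $\SU(m)$, $m\neq3$, the singular set only needs to have capacity zero. For $\SU(3)$ and $G_2$ we allow isolated conical singularities. In these cases nothing more is assumed about the region that replaces the singularities. Under a Ricci curvature bound the result holds for all orbifolds and for strict Calabi--Yau limits of polarized manifolds. As an application, the small resolution of a quintic with one node has no Ricci-flat metric close to the nodal Calabi--Yau metric.
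\end{abstract}

\section{Introduction}

\subsection{Ricci-flat metrics and special holonomy}

A Riemannian spin manifold with a non-zero parallel spinor is Ricci-flat. Its irreducible non-flat local factors have holonomy $\SU(m)$, $\Sp(k)$, $G_2$ or $\Spin(7)$, see \cite{Wa89}. Whether every closed Ricci-flat manifold is covered by such a manifold is a basic problem on Einstein metrics \cite{Be,SS}. There are two obvious places to search for a counterexample.

The first is the neighbourhood of a smooth metric with a parallel spinor, and it is known to contain none. M.~Wang \cite{Wa91} studied the preservation of parallel spinors under Einstein deformations. Dai, Wang and Wei \cite{DWW} showed that nearby metrics of non-negative scalar curvature again have parallel spinors; reducible holonomy and general fundamental groups are treated in \cite{AKWW}. Ammann, Kr\"oncke and M\"uller \cite{AKM} then identified these spinors. Along a divergence free Ricci-flat path they are obtained by the parallel transport of B\"ar, Bourguignon, Gauduchon and Moroianu (BBGM) \cite{BG,BGM}. All these results concern one fixed smooth manifold. They rely on the smoothness of a moduli space or on a spectral gap, and they give no control when the metric degenerates.

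The second place is the neighbourhood of a \emph{singular} space of special holonomy. In dimension four this idea goes back to Page, who proposed to desingularize $T^4/\Z_2$ by Eguchi--Hanson spaces of both orientations. Obstructions to his construction were found by Brendle and Kapouleas \cite{BK} and by Ozuch \cite{Oz}. In Page's construction the spin structure carrying the parallel spinors does not extend to the desingularization.

In higher dimensions there are many candidates for which it does extend, for instance the non-K\"ahler small resolutions of nodal Calabi--Yau threefolds. Index theory does not exclude them: every closed simply connected manifold of dimension six or seven even admits positive scalar curvature \cite{GL}. Nor can one argue that the bubbles must have special holonomy, since a $G_2$-cone can have complete Ricci-flat fillings of generic holonomy \cite{Chi}.

\subsection{The desingularization problem}

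We study the following question.

\begin{quote}
Let $\ol X$ be a singular space whose regular part $X$ has a parallel spinor. Let $M$ be a closed Ricci-flat spin manifold which is close to $\ol X$ and whose spin structure restricts to that of $X$. Must $M$ have a parallel spinor?
\end{quote}

We answer it affirmatively in the cases below. We only need $\scal\geq0$ on $M$, and we show that $M$ has exactly as many parallel spinors as $X$.

In Main Theorem~\ref{mainA}, ``close'' only means that $M$ contains a large compact part of $X$ up to a small $C^1$-error. The topology, the size and the Ricci curvature of the rest of $M$ are arbitrary. The theorem covers
\begin{itemize}
\item all spaces of finite volume with singular set of capacity zero and holonomy $\Spin(7)$, $\Sp(k)$ or $\SU(m)$, $m\neq3$, in particular all projective Calabi--Yau varieties with canonical singularities and such holonomy;
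\item all spaces with isolated conical singularities and without parallel $1$-forms, in particular those with holonomy $\SU(3)$ or $G_2$;
\item all non-collapsed limits of polarized Calabi--Yau manifolds which are strict (see Subsection~\ref{sub.models}) and have isolated singularities.
\end{itemize}
In Main Theorem~\ref{mainB} and Corollary~\ref{cor.GH}, ``close'' refers to the Gromov--Hausdorff distance under a Ricci curvature bound. These results cover
\begin{itemize}
\item all compact orbifolds with a parallel spinor, such as the flat orbifolds $T^6/\Gamma$ and $T^7/\Gamma$ of the generalized Kummer construction;
\item all strict non-collapsed limits of polarized Calabi--Yau manifolds, with no restriction on the singular set.
\end{itemize}
We know of no earlier result of this kind for singular spaces in dimension six or seven. For smooth $X$ we obtain a proof of the theorem of Dai, Wang and Wei which does not use the unobstructedness of deformations.

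The hypothesis on spin structures cannot be dropped for $\scal\geq 0$, see Remark~\ref{rem.BK}, and we say nothing about Page's construction. We also do not treat completely arbitrary non-collapsed limit spaces with holonomy $\SU(3)$ or $G_2$, or with reducible holonomy. For these our argument reduces the question to a property of the limit alone, namely tameness of its parallel forms (Definition~\ref{def.tame}).

Our argument has a parallel in the mechanism of \cite{AKM}. There, as here, spinors for different metrics are compared by BBGM transport, and the unknown is the torsion $\nabla\sigma$ of a spinor $\sigma$. For a divergence free variation $h$ of a metric with $\nabla\sigma=0$, the variation of the torsion is $\frac14D^{T^*M}\cW_\sigma(h)$, where $\cW_\sigma$ is the Wang map. Thus torsion is created in the \emph{image} of the twisted Dirac operator, and Hodge theory makes it orthogonal to the kernel.

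In our situation there is no path of Ricci-flat metrics and no uniform spectral gap. However, we need an analogous orthogonality for only one element of the kernel, the parallel section $\cW_\sigma(g)$. If a parallel spinor is lost in a desingularization, an inhomogeneous Dirac equation in the style of Witten \cite{Wi} yields a limiting torsion $T$ which is not orthogonal to $\cW_\sigma(g)$. We then show that the component of $T$ along $\cW_\sigma(g)$ is a pairing of parallel forms with limits of exact forms, and that it vanishes by Stokes' theorem. The description of torsion by exterior derivatives is classical \cite{FG}. For $G_2$-structures our pairing corresponds to the functional $\int\phi\wedge d\phi$ which appears in \cite{Hi}.

The article is organized as follows. Section~\ref{sec.prelim} contains the definitions and some elementary tools. In Section~\ref{sec.torsion} we construct the limiting torsion, and in Section~\ref{sec.orth} we prove the orthogonality relations. The main theorems are stated and proved in Section~\ref{sec.main}, and Section~\ref{sec.quintic} gives the application to the nodal quintic. Two appendices verify that the singular spaces mentioned above have the properties we use.

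\section{Preliminaries}\label{sec.prelim}

\subsection{Conventions}

The manifolds $X$ and $M_i$ below are connected, without boundary, and of dimension $n\geq3$. Hermitian products are linear in the first slot. We fix an irreducible complex Clifford module $\Sigma_n$, on which vectors act skew-adjointly, and write $\Sigma X$ for the spinor bundle. For even $n$, the chiral parts of $\psi$ are $\psi^\pm$. The space of parallel spinors on $X$ is $\cP(X)$.

Let $(e_a)$ be a local orthonormal frame. For $T\in T^*X\otimes\Sigma X$ we put $T_a=T(e_a)$ and $\cl T=\sum_ae_a\cdot T_a$, so that $D=\cl\circ\nabla$ is the Dirac operator. The Wang map is $\cW_\sigma(h)=\sum_{a,b}h_{ab}\,e^a\otimes e_b\cdot\sigma$. It satisfies
\begin{equation}\label{eq.wang}
\<\cl T,\sigma\>=-\<T,\cW_\sigma(g)\>.
\end{equation}
On a closed spin manifold $M$ with $\scal\geq0$, the formula $D^2=\nabla^*\nabla+\frac14\scal$ gives
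\begin{equation}\label{eq.lich}
\|\nabla\psi\|_{L^2}\leq\|D\psi\|_{L^2},\qquad \ker D=\cP(M).
\end{equation}

\subsection{Singular spaces and their approximations}\label{sub.models}

We describe a singular space by its regular part.

\begin{defin}\label{def.model}
A \emph{model} is a possibly incomplete Riemannian spin manifold $(X,g)$ with $\cP(X)\neq0$ and finite volume, on which there are functions $\chi_k\in C^\infty_c(X,[0,1])$ such that $\|d\chi_k\|_{L^2}\to0$ and such that $\chi_k=1$ on any given compact set for large $k$. Its metric completion is denoted by $(\ol X,d)$.
\end{defin}

The following three types of spaces are models with compact $\ol X$, see Appendix~\ref{app.cap}. In the first two we assume that a spin structure with $\cP(X)\neq0$ is given on $X$.
\begin{description}
\item[(O)] $X$ is the regular part of a compact Riemannian orbifold.
\item[(C)] Outside a compact set, $X$ is diffeomorphic to $(0,1)\times Y$, and $g$ is uniformly equivalent to $dr^2+r^2g_Y$ there. Here $Y$ is closed, and possibly disconnected or empty.
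\item[(CY)] $X$ is the regular set of a Gromov--Hausdorff limit of compact Ricci-flat K\"ahler manifolds of complex dimension $m\geq2$ with trivial canonical bundle, integral K\"ahler class and uniformly bounded diameter. We use the spin structure with $\Sigma X=\Lambda^{0,*}X$. We require $X$ to be \emph{strict}: it has no non-zero parallel $(p,0)$-form for $0<p<m$.
\end{description}
In type (CY), the space $\cP(X)$ is spanned by $1$ and $\ol\Omega$, where $\Omega$ is the parallel holomorphic volume form.

\begin{defin}\label{def.approx}
A sequence of closed Riemannian spin $n$-manifolds $(M_i,g_i)$ \emph{approximates} the model $X$ if there are an exhaustion of $X$ by open sets $U_i$ and open embeddings $\iota_i\colon U_i\to M_i$ preserving orientations and spin structures, such that $\iota_i^*g_i\to g$ in $C^1_{\loc}(X)$.

The approximation is \emph{tight} if in addition $\ol X$ is compact, $\Ric_{g_i}$ is uniformly bounded below, $\vol(M_i)\to\vol(X)$, and there are $\delta_i\to0$ such that $\iota_i$ distorts the distance $d$ by at most $\delta_i$ and has $\delta_i$-dense image.
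\end{defin}

We identify $U_i$ with its image in $M_i$.

\subsection{Comparing spinors by BBGM transport}

Let $(M_i,g_i)$ approximate $X$. The BBGM transport along the segment from $g$ to $g_i$ is an isomorphism between the $\Spin(n)$-principal bundles of the two metrics over $U_i$. We use it to identify the spinor bundles. This identification is unitary and respects every $\Spin(n)$-equivariant algebraic operation. The induced automorphism of $TU_i$ tends to the identity. The difference $\nabla^{g_i}-\nabla^g$ is an operator of order zero, locally bounded by $C|\nabla^gg_i|$, see \cite{BG}. Hence it tends to zero locally uniformly.

\begin{lemma}\label{lem.compact}
Let $s_i$ be smooth spinors, or smooth $p$-forms, on $U_i$. Assume that $\nabla^{g_i}s_i$ is bounded in $L^2_{\loc}(X)$. Then a subsequence satisfies one of the following.
\begin{enumerate}[{\rm(1)}]
\item The $s_i$ converge weakly in $H^1_{\loc}$ to a section $s$, and $\nabla^{g_i}s_i\rightharpoonup\nabla^gs$ in $L^2_{\loc}$.
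\item There are $a_i\to\infty$ such that $s_i/a_i$ converges in $H^1_{\loc}$ to a non-zero parallel section.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a compact ball $K_0\subset X$ and put $a_i=\|s_i\|_{L^2(K_0)}$. Let $K\supset K_0$ be a connected smooth compact domain. Kato's inequality and the Poincar\'e inequality for the function $|s_i|_{g_i}$ give $\|s_i\|_{L^2(K)}\leq C_K(a_i+1)$. Consequently
\[
\|\nabla^gs_i-\nabla^{g_i}s_i\|_{L^2(K)}=o(a_i+1).
\]
If $(a_i)$ has a bounded subsequence, we obtain (1). Otherwise $s_i/a_i$ is bounded in $L^2_{\loc}$, has norm one on $K_0$, and $\nabla^g(s_i/a_i)\to0$ in $L^2_{\loc}$. Rellich's theorem gives (2).
\end{proof}

The next lemma requires no bound on the section $s$ itself.

\begin{lemma}\label{lem.stokes}
Let $X$ be a model and $E$ a bundle of spinors or forms. Let $s\in H^1_{\loc}(E)$ with $\nabla s\in L^2$, and let $Z$ be a parallel section of $T^*X\otimes E$. Then $\int_X\<\nabla s,Z\>=0$.
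\end{lemma}

\begin{proof}
Put $s_R=\min(1,R/|s|)\,s$. Then $|s_R|\leq R$ and $|\nabla s_R|\leq|\nabla s|$, and $\nabla s_R\to\nabla s$ almost everywhere as $R\to\infty$. Integration by parts gives
\[
\Bigl|\int_X\chi_k\<\nabla s_R,Z\>\Bigr|=\Bigl|\int_X\<d\chi_k\otimes s_R,Z\>\Bigr|\leq R\,|Z|\vol(X)^{1/2}\|d\chi_k\|_{L^2}.
\]
Let $k\to\infty$ and then $R\to\infty$, using dominated convergence.
\end{proof}

\subsection{Some facts about spinor bilinears}\label{sub.bilinear}

For $\psi,\phi\in\Sigma_n$ define a complex form of mixed degree by
\[
B(\psi,\phi)=\sum_I\<\psi,e_I\cdot\phi\>\,e^I,
\]
where $I$ runs through all increasing multi-indices. Equivalently, $\<B(\psi,\phi),\gamma\>=\<\psi,\gamma\cdot\phi\>$ for all forms $\gamma$. The part of degree $p$ is denoted by $B^p$. We have
\begin{align}
(e^a\wedge{}-e_a\lrcorner\,)\,B(\psi,\phi)&=B(e_a\cdot\psi,\phi),\label{eq.cliff}\\
\<B(\psi,\phi),B(\tau,\tau')\>&=c_n\<\psi,\tau\>\<\tau',\phi\>,\qquad c_n=2^n/\dim\Sigma_n.\label{eq.fierz}
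\end{align}
The first identity holds because $e^a\wedge{}-e_a\lrcorner$ is left multiplication by $e_a$ in the Clifford algebra, which is skew-adjoint. The second is Schur's orthogonality relation for the irreducible representation $\Sigma_n$ of the finite group $\{\pm e_I\}$.

We fix a $\Spin(n)$-equivariant anti-unitary map $j\colon\Sigma_n\to\Sigma_n$, see \cite[Sec.~1.7]{Fr}. If $n=2m$ with $m$ odd, then $j$ exchanges $\Sigma_n^+$ and $\Sigma_n^-$. Moreover,
\[
\Lambda^2\Sigma_n^+\cong\Lambda^{m-2}\C^n\oplus\Lambda^{m-6}\C^n\oplus\cdots,
\]
see \cite[Chap.~4]{Ad}. So for $p<m$ with $p\equiv m\pmod4$, the complex bilinear equivariant map $(\psi,\phi)\mapsto B^p(\psi,j\phi)$ is \emph{symmetric} on $\Sigma_n^+\times\Sigma_n^+$.

\section{The torsion of a lost parallel spinor}\label{sec.torsion}

In this section and the next we make the following assumption, which will lead to a contradiction.
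\begin{equation}\label{ass}\tag{$*$}
\begin{gathered}
\text{$(M_i,g_i)$ approximates the model $X$, and for all $i$}\\
\scal_{g_i}\geq0\quad\text{and}\quad\dim\cP(M_i)<\dim\cP(X).
\end{gathered}
\end{equation}
We fix a function $\chi\in C_c^\infty(X,[0,1])$ which is not identically zero. Derivatives of sections over $M_i$ are taken with respect to $g_i$.

\begin{proposition}\label{prop.torsion}
Assume \eqref{ass}. After passing to a subsequence, there are smooth spinors $\psi_i$ on $M_i$, real numbers $a_i$ with $|a_i|\to\infty$, a spinor $\sigma\in\cP(X)$ with $|\sigma|=1$, and $T\in L^2(T^*X\otimes\Sigma X)$ with the following properties.
\begin{enumerate}[{\rm(1)}]
\item $\|\nabla\psi_i\|_{L^2(M_i)}$ is bounded, $\nabla\psi_i\rightharpoonup T$ in $L^2_{\loc}(X)$, and
\begin{equation}\label{eq.clT}
\cl T=\chi\sigma.
\end{equation}
\item $\psi_i/a_i\to\sigma$ in $L^2_{\loc}(X)$, and $\psi_i/a_i$ is uniformly bounded on compact subsets of $X$.
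\item If $n$ is even, then $|\sigma^+|^2=|\sigma^-|^2=\frac12$.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard $\cP=\cP(X)$ as a real Euclidean space with the pointwise product $\Re\<\sigma,\tau\>$, which is constant on $X$. Let $(\,\cdot\,,\cdot\,)_i$ be the real part of the $L^2$-product on $M_i$, and let $D_i$ be the Dirac operator of $M_i$. For $\tau\in\cP$ and large $i$, we view $\chi\tau$ as a spinor on $M_i$. By \eqref{ass}, the space
\[
\cP_i=\{\tau\in\cP\mid(\kappa,\chi\tau)_i=0\text{ for all }\kappa\in\cP(M_i)\}
\]
is non-zero. By \eqref{eq.lich}, for each $\tau\in\cP_i$ there is a unique spinor $G_i\tau\perp\cP(M_i)$ with $D_iG_i\tau=\chi\tau$. The bilinear form
\[
(G_i\tau,\chi\tau')_i=(G_i\tau,D_iG_i\tau')_i
\]
on $\cP_i$ is symmetric. Let $\sigma_i\in\cP_i$ be a unit eigenvector, with eigenvalue $\lambda_i$.

The linear functional $\tau\mapsto(G_i\sigma_i,\chi\tau)_i-\lambda_i\Re\<\sigma_i,\tau\>$ on $\cP$ vanishes on $\cP_i$. By the definition of $\cP_i$ it equals $\tau\mapsto(\kappa_i,\chi\tau)_i$ for some $\kappa_i\in\cP(M_i)$. Thus $\psi_i=G_i\sigma_i-\kappa_i$ satisfies
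\begin{equation}\label{eq.psi}
D_i\psi_i=\chi\sigma_i,\qquad(\psi_i,\chi\tau)_i=0\quad\text{for all $\tau\in\cP$ with }\Re\<\sigma_i,\tau\>=0.
\end{equation}
By \eqref{eq.lich} we have $\|\nabla\psi_i\|_{L^2(M_i)}\leq\|\chi\sigma_i\|_{L^2(M_i)}\leq C$. Along a subsequence, $\sigma_i\to\sigma$ and $\nabla\psi_i\rightharpoonup T$. Then $T\in L^2(X)$ by lower semicontinuity, and \eqref{eq.clT} follows from \eqref{eq.psi}. This proves (1).

Now apply Lemma~\ref{lem.compact} to $\psi_i$. In its first alternative we would have $T=\nabla\psi$ for some $\psi$. As $\cW_\sigma(g)$ is parallel, \eqref{eq.wang} and Lemma~\ref{lem.stokes} would give
\[
0=\int_X\<\cl T,\sigma\>=\int_X\chi>0.
\]
So there are $a_i\to\infty$ such that $\psi_i/a_i$ converges to some non-zero $\hat\sigma\in\cP$. By \eqref{eq.psi}, $\hat\sigma$ is orthogonal to every $\tau\in\cP$ that is orthogonal to $\sigma$. Hence it is a real multiple of $\sigma$. After multiplying all $a_i$ by one non-zero real constant, we have $\hat\sigma=\sigma$.

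Furthermore,
\[
\nabla^*\nabla\psi_i+\tfrac14\scal_{g_i}\psi_i=D_i(\chi\sigma_i),
\]
and the right hand side is uniformly bounded. By Kato's inequality, $d^*d|\psi_i|\leq C$ holds weakly. The local maximum principle \cite[Thm.~8.17]{GT} gives $\sup_K|\psi_i|\leq C_K|a_i|$ for compact $K\subset X$. This proves (2).

If $n$ is even, then $D_i\psi_i^\pm=\chi\sigma_i^\mp$. As $D_i$ is self-adjoint, $(\chi\sigma_i^-,\psi_i^-)_i=(\psi_i^+,\chi\sigma_i^+)_i$. Dividing by $a_i$ and letting $i\to\infty$ gives (3).
\end{proof}

\begin{rem}
The numbers $|a_i|$ may grow much faster than $\|g_i-g\|_{C^1(K)}^{-1}$. Therefore $T$ cannot be computed by linearizing at $g$. We will use exterior derivatives instead, because they do not depend on the metric.
\end{rem}

\section{The limiting torsion is orthogonal to parallel forms}\label{sec.orth}

We keep assumption \eqref{ass} and the objects of Proposition~\ref{prop.torsion}. Let
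\[
Q\colon\Sigma_n\times\Sigma_n\to\Lambda^p\C^n
\]
be real bilinear and $\Spin(n)$-equivariant. Consider the $p$-forms $\Phi_i=a_i^{-1}Q(\psi_i,\psi_i)$ on $M_i$. They satisfy
\begin{equation}\label{eq.nablaPhi}
\nabla\Phi_i=Q(\nabla\psi_i,\psi_i/a_i)+Q(\psi_i/a_i,\nabla\psi_i).
\end{equation}
By parts (1) and (2) of Proposition~\ref{prop.torsion}, we have weak convergence in $L^2_{\loc}(X)$:
\[
\nabla\Phi_i\rightharpoonup S_Q:=Q(T,\sigma)+Q(\sigma,T),\qquad
d\Phi_i\rightharpoonup\alpha_Q:=\sum_ae^a\wedge S_Q(e_a).
\]
Both $S_Q$ and $\alpha_Q$ lie in $L^2(X)$.

We want to test $\alpha_Q$ against parallel forms. For this, the latter have to be carried over to closed forms on $M_i$.

\begin{defin}\label{def.tame}
A parallel complex form $\eta$ on $X$ is \emph{tame} if, in the sense of distributions,
\[
\eta=\eta_c+d\beta+F^*\theta.
\]
Here $\eta_c$ and $\beta$ are bounded measurable forms, and $\eta_c$ is closed with compact support in $X$. The map $F\colon X\to\R^N$ is smooth, with $F$ and $dF$ bounded, and $\theta$ is a smooth closed form on a neighbourhood of the closure of $F(X)$. If one can take $\theta=0$, then $\eta$ is \emph{strongly tame}.
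\end{defin}

\begin{proposition}\label{prop.orth}
Let $\eta$ be a parallel form of degree $n-p-1$.
\begin{enumerate}[{\rm(1)}]
\item If $X$ has no non-zero parallel $p$-form, then $\int_X\<S_Q,Z\>=0$ for every parallel section $Z$ of $T^*X\otimes\Lambda^pT^*X\otimes\C$. In particular $\int_X\alpha_Q\wedge\eta=0$.
\item If $\eta$ is strongly tame, then $\int_X\alpha_Q\wedge\eta=0$.
\item If $\eta$ is tame and the approximation is tight, then $\int_X\alpha_Q\wedge\eta=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Apply Lemma~\ref{lem.compact} to $\Phi_i$. The second alternative is excluded by hypothesis. So $S_Q=\nabla\Phi$ for some $\Phi\in H^1_{\loc}$, and Lemma~\ref{lem.stokes} applies.

(2) If $\gamma$ is a bounded closed form with compact support in $X$, then $\int_Xd\Phi_i\wedge\gamma=0$ for large $i$. Hence $\int_X\alpha_Q\wedge\gamma=0$. We use this for $\gamma=\eta_c$ and for
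\[
\gamma=d(\chi_k\beta)=\chi_k\,d\beta+d\chi_k\wedge\beta.
\]
As $\beta$ and $d\beta$ are bounded, $d(\chi_k\beta)\to d\beta$ in $L^2(X)$. Thus $\int_X\alpha_Q\wedge(\eta_c+d\beta)=0$.

(3) By the argument for (2), it remains to treat $F^*\theta$. Let $L=\sup|dF|$, so that $F$ is $L$-Lipschitz for $d$. Let $K\subset X$ be a smooth compact domain which is $\delta$-dense in $\ol X$, and let $d_i$ be the distance of $M_i$.

We claim that $d_i\geq d/2$ on $K\times K$ for large $i$. Choose $r>0$ such that the closed $2r$-neighbourhood $K'$ of $K$ in $\ol X$ lies in $X$. If $d(x,y)\geq r$, the claim follows from $\delta_i\to0$. If $d(x,y)<r$, then a curve in $M_i$ from $x$ to $y$ either stays in $K'$, or has an initial piece in $K'$ of $g$-length at least $2r$. In both cases its $g_i$-length is at least $(1-o(1))\,d(x,y)$. This proves the claim.

By McShane's extension theorem, $F|_K$ extends to a map $F_i\colon M_i\to\R^N$ with Lipschitz constant $2L\sqrt N$. For large $i$ the set $K$ is $2\delta$-dense in $M_i$. So $F_i(M_i)$ lies within distance $4L\sqrt N\delta$ of $F(X)$. For all small $\delta$, it therefore lies in one fixed compact subset of the domain of $\theta$. Then $F_i^*\theta$ is bounded by a constant independent of $K$ and $i$. It is closed in the sense of distributions, as one sees by mollifying $F_i$. Hence
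\[
\int_Kd\Phi_i\wedge F^*\theta=-\int_{M_i\setminus K}d\Phi_i\wedge F_i^*\theta.
\]
Using \eqref{eq.nablaPhi} and the bound on $\|\nabla\psi_i\|_{L^2(M_i)}$, we obtain
\begin{equation}\label{eq.rest}
\Bigl|\int_K\alpha_Q\wedge F^*\theta\Bigr|\leq C\limsup_{i\to\infty}\|\psi_i/a_i\|_{L^2(M_i\setminus K)},
\end{equation}
with $C$ independent of $K$.

The $M_i$ have bounded diameter and Ricci curvature bounded below, so they satisfy a uniform Poincar\'e inequality. If $\mu_i$ is the mean value of $|\psi_i|$ on $M_i$, then Kato's inequality gives
\[
\bigl\||\psi_i|-\mu_i\bigr\|_{L^2(M_i)}\leq C.
\]
Restricting this to a fixed ball in $X$ shows that $\mu_i/|a_i|\to1$. As $|a_i|\to\infty$ and $\vol(M_i)\to\vol(X)$, the upper limit in \eqref{eq.rest} is at most $\vol(X\setminus K)^{1/2}$. Now let $K$ exhaust $X$.
\end{proof}

We call a parallel $q$-form \emph{admissible} if at least one of the following holds:
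\begin{itemize}
\item $q=n$;
\item $q=0$ and $X$ has no non-zero parallel $1$-form;
\item the form is strongly tame;
\item the form is tame and the approximation is tight.
\end{itemize}
We now allow $Q$ to take values in forms of mixed degree, and put
\[
\Xi_Q=\sum_a(e^a\wedge{}-e_a\lrcorner\,)\,S_Q(e_a).
\]
This is the weak limit of $(d+d^*)\Phi_i$.

\begin{corollary}\label{cor.orth}
Let $\eta$ be a parallel form such that all homogeneous components of $\eta$ and of $*\eta$ are admissible. Then $\int_X\<\Xi_Q,\eta\>=0$.
\end{corollary}

\begin{proof}
Let $\eta^q$ and $Q^q$ be the components of degree $q$. Then
\[
\int_X\<\Xi_Q,\eta^q\>=\int_X\alpha_{Q^{q-1}}\wedge*\ol{\eta^q}\;\pm\int_X\alpha_{*Q^{q+1}}\wedge\ol{\eta^q}.
\]
The first term is absent for $q=0$ and the second for $q=n$, so no test form has degree $n$. The map $*Q^{q+1}$ is again equivariant, and complex conjugation preserves admissibility. Hence both terms vanish by Proposition~\ref{prop.orth}. If the test form has degree zero and $X$ has no parallel $1$-form, we use part (1) with $p=n-1$.
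\end{proof}

\section{Desingularization preserves parallel spinors}\label{sec.main}

For a model $X$, let $G_X\subset\Spin(n)$ be the subgroup that fixes the values of all parallel spinors at one point. If the holonomy group of $X$ is $\SU(m)$, $\Sp(k)$, $G_2$ or $\Spin(7)$, then $G_X$ is this group.

\begin{maintheorem}[Arbitrary fillings]\label{mainA}
Let $X$ be a model which satisfies one of the following conditions.
\begin{enumerate}[{\rm(a)}]
\item The dimension is even and all parallel spinors have the same chirality. This holds for holonomy $\Spin(7)$, $\Sp(k)$ and $\SU(2k)$.
\item The holonomy group is $\SU(m)$, where $n=2m$ and $m\geq5$ is odd.
\item $X$ is of type {\rm(C)} and has no non-zero parallel $1$-form.
\item $X$ is of type {\rm(CY)} and $\ol X\setminus X$ is finite.
\end{enumerate}
Let $(M_i,g_i)$ approximate $X$, with $\scal_{g_i}\geq0$. Then for all large $i$
\[
\dim\cP(M_i)=\dim\cP(X).
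\]
Moreover, $g_i$ is Ricci-flat, and the holonomy group of its spin connection is conjugate to a subgroup of $G_X$.
\end{maintheorem}

Equivalently, there are a compact set $K\subset X$ and an $\varepsilon>0$ such that the conclusion holds for every closed spin manifold $(M,g')$ with $\scal_{g'}\geq0$ which contains a neighbourhood of $K$, compatibly with the spin structures, and satisfies $\|g'-g\|_{C^1(K)}<\varepsilon$.

\begin{maintheorem}[Tight approximations]\label{mainB}
Let $X$ be of type {\rm(O)}, {\rm(C)} or {\rm(CY)}, or let $X$ be any model whose parallel forms are all tame. Let $(M_i,g_i)$ be a tight approximation of $X$ with $\scal_{g_i}\geq0$. Then the conclusions of Main Theorem~\ref{mainA} hold.
\end{maintheorem}

\begin{proof}[Proof of both theorems]
Consider pointwise orthonormal $\ell$-tuples of parallel spinors on infinitely many $M_i$. They are bounded in $C^1_{\loc}(X)$. So a subsequence converges locally uniformly to an orthonormal $\ell$-tuple in $\cP(X)$. This shows that $\dim\cP(M_i)\leq\dim\cP(X)$ for large $i$.

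Suppose that equality holds. Then $g_i$ is Ricci-flat, and its holonomy group fixes a tuple of spinors close to an orthonormal basis of $\cP(X)$. By the slice theorem for compact group actions, the stabilizer of such a tuple is conjugate to a subgroup of $G_X$.

It remains to exclude that a subsequence satisfies \eqref{ass}. Assume that it does, and let $\sigma$ and $T$ be as in Proposition~\ref{prop.torsion}.

\medskip
\noindent\textbf{Case of one chirality.} Condition (a) contradicts part (3) of Proposition~\ref{prop.torsion}. This also settles type (CY) for even $m$, since $1$ and $\ol\Omega$ then have the same chirality.

\medskip
\noindent\textbf{Case of holonomy $\SU(m)$, $m\geq5$ odd.} Let $\omega$ be the K\"ahler form. Choose $p\in\{1,3\}$ with $p\equiv m\pmod4$, and put $Q(\psi,\phi)=B^p(\psi^+,j\phi^+)$. This map is symmetric by Subsection~\ref{sub.bilinear}, so
\[
S_Q(e_a)=2B^p(T_a^+,j\sigma^+).
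\]
The parallel spinors of each chirality form a complex line, and $\sigma^\pm\neq0$. Hence $j\sigma^+$ is a non-zero constant multiple of $\sigma^-$.

Up to a global sign, $\omega$ acts on $\Lambda^{0,q}\subset\Sigma X$ by $\sqrt{-1}\,(2q-m)$. The spinor $\sigma^-$ lies in $\Lambda^{0,0}$ or in $\Lambda^{0,m}$. Therefore
\[
(e^a\wedge\omega)\cdot\sigma^-=\tfrac12(e_a\cdot\omega+\omega\cdot e_a)\cdot\sigma^-=\pm\sqrt{-1}\,(m-1)\,e_a\cdot\sigma^-.
\]
Define a parallel section $Z$ by $Z(e_a)=e^a\wedge\omega^{(p-1)/2}$. For both values of $p$ there is a constant $c\neq0$ such that
\[
\<S_Q,Z\>=c\sum_a\<T_a^+,e_a\cdot\sigma^-\>=-c\,\<\cl T,\sigma^-\>=-\frac c2\,\chi.
\]
But $X$ has no non-zero parallel form of degree $1$ or $3$. This contradicts Proposition~\ref{prop.orth}\,(1).

\medskip
For the remaining cases we take $Q(\psi,\phi)=B(\psi,\phi)$ and $Q'(\psi,\phi)=B(\psi,j\phi)$. By \eqref{eq.cliff} and \eqref{eq.clT},
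\begin{equation}\label{eq.Xi}
\begin{aligned}
\Xi_Q&=\chi B(\sigma,\sigma)+\sum_aB(e_a\cdot\sigma,T_a),\\
\Xi_{Q'}&=\chi B(\sigma,j\sigma)+\sum_aB(e_a\cdot\sigma,jT_a).
\end{aligned}
\end{equation}

\noindent\textbf{Case of type (CY), $m$ odd.} The parallel form $\eta=B(\sigma^+,\sigma^+)$ is $\SU(m)$-invariant and has only components of even degree. As $m$ is odd, it is a polynomial in $\omega$, and so is $*\eta$. Since $X$ is strict, it has no non-zero parallel $1$-form. By Lemma~\ref{lem.tame}\,(3), all powers of $\omega$ are admissible, both under condition (d) and for a tight approximation.

The $1$-form $\sum_a\<e_a\cdot\sigma,\sigma^+\>e^a$ is parallel, hence zero. So \eqref{eq.fierz} and \eqref{eq.Xi} give
\[
\<\Xi_Q,\eta\>=c_n\chi\,|\sigma^+|^4+c_n\sum_a\<e_a\cdot\sigma,\sigma^+\>\<\sigma^+,T_a\>=\frac{c_n}4\,\chi.
\]
This contradicts Corollary~\ref{cor.orth}.

\medskip
\noindent\textbf{Case that all parallel forms are admissible.} By Lemma~\ref{lem.tame}, this covers condition (c) and all remaining cases of Main Theorem~\ref{mainB}. From \eqref{eq.fierz}, \eqref{eq.Xi} and $\<j\sigma,jT_a\>=\<T_a,\sigma\>$ we get
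\begin{align*}
\<\Xi_Q,B(\sigma,\sigma)\>&=c_n\chi+c_n\sum_a\<e_a\cdot\sigma,\sigma\>\<\sigma,T_a\>,\\
\<\Xi_{Q'},B(\sigma,j\sigma)\>&=c_n\chi+c_n\sum_a\<e_a\cdot\sigma,\sigma\>\<T_a,\sigma\>.
\end{align*}
The number $\<e_a\cdot\sigma,\sigma\>$ is imaginary, while $\<\sigma,T_a\>+\<T_a,\sigma\>$ is real. So the sum of the two lines has real part $2c_n\chi$, whose integral is positive. However, $B(\sigma,\sigma)$ and $B(\sigma,j\sigma)$ are parallel, so both lines integrate to zero by Corollary~\ref{cor.orth}. This contradiction completes the proof.
\end{proof}

Now let $X$ be of type (O), (C) or (CY). Let $(M_i,g_i)$ be closed $n$-manifolds with uniformly bounded Ricci curvature which converge to $\ol X$ in the Gromov--Hausdorff sense. By the theorems of Anderson, Cheeger and Colding \cite{An,CC}, we have $\vol(M_i)\to\vol(X)$. Moreover, on an exhaustion of $X$ the Gromov--Hausdorff approximations can be chosen as embeddings $\iota_i$ with $\iota_i^*g_i\to g$ in $C^{1,\alpha}_{\loc}$. So all conditions for a tight approximation hold, except possibly the one on spin structures.

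\begin{corollary}\label{cor.GH}
In this situation assume that the $M_i$ are spin and that $\scal_{g_i}\geq0$; for example, they may be Ricci-flat. Assume that the $\iota_i$ preserve the spin structures, or that $H_1(X;\Z_2)=0$. Then $\dim\cP(M_i)=\dim\cP(X)$ for all large $i$.
\end{corollary}

\begin{proof}
Under the first assumption this is Main Theorem~\ref{mainB}. Under the second, orient $M_i$ compatibly with $X$. For every smooth compact domain $K$, the map $H_1(K;\Z_2)\to H_1(U_i;\Z_2)$ is zero for large $i$. So the two spin structures agree on $K$. After shrinking the $U_i$, the first assumption holds.
\end{proof}

\begin{rem}\label{rem.BK}
Brendle and Kapouleas \cite{BK} construct a non-stationary ancient Ricci flow on a closed $4$-manifold. As $t\to-\infty$ it converges to $T^4/\Z_2$, and its Ricci curvature tends to zero. Such a flow has positive scalar curvature. Hence both main theorems become false if the condition on spin structures is omitted.
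\end{rem}

\section{A non-K\"ahler resolution of the quintic}\label{sec.quintic}

Let $V\subset\CP^4$ be a quintic whose only singularity is one ordinary double point, and let $X$ be its regular part. Let $g$ be the singular Ricci-flat K\"ahler metric of \cite{EGZ} in the hyperplane class $H$, with K\"ahler form $\omega$. By a theorem of Hein and Sun \cite{HS}, $g$ is asymptotic at the node to the Stenzel cone. So $X$ is of type (C).

Let $M\supset X$ be a small resolution of $V$. We recall the standard topology of this conifold transition. Both $M$ and $X$ are simply connected, $M$ is spin, $H^2(M;\Z)=\Z H$, and
\[
H^3=5,\qquad p_1(M)\cdot H=-100,\qquad b_3(M)=202.
\]
A smooth quintic has $b_3=204$. The exceptional curve is null-homologous, so the complex manifold $M$ is not K\"ahler. On the other hand, $M$ is glued from two Ricci-flat pieces, namely $X$ and the resolved conifold, and it admits metrics of positive scalar curvature \cite{GL}. This makes $M$ a natural candidate for a gluing construction of a Ricci-flat metric of generic holonomy.

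\begin{corollary}\label{cor.quintic}
There are a compact set $K\subset X$ and an $\varepsilon>0$ such that no Riemannian metric $g'$ on $M$ with $\|g'-g\|_{C^1(K)}<\varepsilon$ has non-negative scalar curvature. In particular, no such metric is Ricci-flat.
\end{corollary}

\begin{proof}
Otherwise there are metrics $g_i$ on $M$ with $\scal_{g_i}\geq0$ which approximate $X$. A parallel $1$-form on $X$ is exact, so it vanishes by Lemma~\ref{lem.stokes}. We can thus apply Main Theorem~\ref{mainA}\,(c). Together with the first paragraph of its proof, it shows that along a subsequence the $g_i$ are Ricci-flat and K\"ahler with trivial canonical bundle, for complex structures which converge in $C^1_{\loc}$ to that of $X$. We will show that these complex manifolds $M_i$ are smooth quintics, contradicting $b_3(M)=202$.

The K\"ahler class of $M_i$ is $c_iH$. Evaluating on a cycle in $X$ gives $c_i\to1$, and we rescale to $c_i=1$. Then $H=c_1(L_i)$ for an ample line bundle $L_i$, and $\vol(M_i)=\vol(X)$. As $c_2(M_i)=-p_1(M)/2$, Kodaira vanishing and Riemann--Roch give
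\[
h^0(M_i,L_i)=\frac56+\frac{50}{12}=5.
\]
The $M_i$ have fixed volume and contain a ball of fixed radius with volume bounded below. By volume comparison their diameters are bounded. Give $L_i$ a Hermitian metric whose Chern form is the K\"ahler form. Then holomorphic sections of unit $L^2$-norm are uniformly bounded \cite[Prop.~2.1]{DS}.

Since $X$ is simply connected, the connections on $L_i|_X$ converge locally, after gauge transformations, to the connection on $\mathcal O(1)|_X$ with Chern form $\omega$. By elliptic estimates, orthonormal bases of $H^0(M_i,L_i)$ subconverge in $C^1_{\loc}$ to holomorphic sections of $\mathcal O(1)|_X$. The limits are orthonormal, because the sections are uniformly bounded and no volume is lost. They extend over the node by normality, and so they form a basis of the linear forms. Thus, up to a linear change of coordinates, the rational maps $f_i\colon M_i\dashrightarrow\CP^4$ defined by $L_i$ converge on $X$ to the inclusion.

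Choose a line which meets $V$ transversally in five points of $X$. It is cut out by three linear forms. For large $i$, the corresponding three sections of $L_i$ have five transversal common zeros outside the base locus, with distinct images. The same holds for all nearby lines. As $L_i$ is ample, every connected component of the common zero set contributes positively to $L_i^3=5$, see \cite[Sec.~12.2]{Fu}. Hence the base locus is empty, and $f_i$ is a finite morphism.

Its image $V_i$ has degree at least five, and $\deg f_i\cdot\deg V_i=5$. So $f_i$ is the normalization of a quintic $V_i$. Both $M_i$ and $V_i$ have trivial dualizing sheaf, so the conductor of $f_i$ is trivial. Therefore $f_i$ is an isomorphism, and $M_i$ is a smooth quintic.
\end{proof}

\appendix

\section{Singular sets of capacity zero}\label{app.cap}

We check the conditions of Definition~\ref{def.model}. In types (O) and (C) the volume is finite and the completion is compact. The singular set of an oriented orbifold has codimension at least two, and a conical point has codimension $n$. So the usual logarithmic cut-off functions can serve as $\chi_k$.

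\begin{lemma}\label{lem.cap}
Let $X$ be the regular locus of a normal projective variety $V\subset\CP^N$ of dimension $m$. Let $\omega$ be a K\"ahler metric on $X$ of the form $c\,\omega_{\FS}+dd^cv$ with $v$ bounded. Then $X$ has finite volume and admits cut-off functions as in Definition~\ref{def.model}.
\end{lemma}

\begin{proof}
Since $v$ is bounded, $\int_X\omega^m$ and $\int_X\omega_{\FS}\wedge\omega^{m-1}$ are finite by the Chern--Levine--Nirenberg inequalities. Let $s_l$ be homogeneous polynomials of equal degree which cut out $V\setminus X$, and put $u=\log\sum_l|s_l|^2_{\FS}$. Then $dd^cu\geq-C\omega_{\FS}$.

Let $\xi$ be smooth and non-decreasing, with $\xi=0$ on $(-\infty,-2]$ and $\xi=1$ on $[-1,\infty)$. Put $\chi_k=\xi(u/k)$. By Stokes' theorem,
\[
\frac1k\int_X\xi'(u/k)\,du\wedge d^cu\wedge\omega^{m-1}=-\int_X\chi_k\,dd^cu\wedge\omega^{m-1}\leq C'.
\]
Hence $\|d\chi_k\|^2_{L^2}=O(1/k)$.
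\end{proof}

The lemma applies to the Ricci-flat metrics constructed in \cite{EGZ} on polarized varieties with canonical singularities and trivial canonical bundle. Their holonomy groups are determined in \cite{GGK}.

It also applies to type (CY). Let $(N_l,\omega_l,L_l)$ be the polarized manifolds that converge to $\ol X$. We use the following results of Donaldson and Sun \cite[Thms.~1.1 and 1.2, Prop.~2.1, Sec.~4]{DS}. There are $k$ and $C$ such that $L^2$-orthonormal bases $(s_\nu)$ of $H^0(N_l,L_l^k)$ satisfy
\[
C^{-1}\leq\rho_l:=\sum_\nu|s_\nu|^2\leq C,\qquad|\nabla s_\nu|\leq C.
\]
The associated maps to $\CP^N$ subconverge to a homeomorphism $F$ from $\ol X$ onto a normal projective variety, and $F$ maps $X$ biholomorphically onto the regular locus. On $X$ the convergence is smooth. With $d^c$ suitably normalized, it follows that
\begin{equation}\label{eq.DS}
k\,\omega=F^*\omega_{\FS}-dd^c\log\rho,
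\end{equation}
where $dF$, $\log\rho$ and $d\log\rho$ are bounded on $X$.

\section{Tameness of parallel forms}\label{app.tame}

\begin{lemma}\label{lem.tame}\
\begin{enumerate}[{\rm(1)}]
\item In type {\rm(O)}, all parallel forms are tame.
\item In type {\rm(C)}, all parallel forms are tame, and those of positive degree are strongly tame.
\item In type {\rm(CY)}, all powers of $\omega$ are tame. If $\ol X\setminus X$ is finite, then all positive powers are strongly tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Constant functions are always tame, with constant $\theta$.

(1) A parallel form $\eta$ on $X$ extends to a smooth parallel orbifold form. Indeed, in an orbifold chart it is bounded and parallel outside finitely many submanifolds of codimension at least two, and hence weakly parallel on the whole chart.

Using invariant polynomials in the charts and cut-off functions, choose an injective map $F\colon\ol X\to\R^N$ which is smooth in the orbifold sense. By continuity of \v Cech cohomology, every class in $H^*(\ol X;\C)$ is pulled back from an open neighbourhood of $F(\ol X)$. The smooth orbifold forms compute $H^*(\ol X;\C)$, see \cite{Sa}. Hence $\eta=F^*\theta+d\beta$ with a closed form $\theta$ on such a neighbourhood and a smooth orbifold form $\beta$. By compactness, $dF$ and $\beta$ are bounded.

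(2) Let $\eta$ be parallel of degree $q\geq1$. On $(0,1)\times Y$ write $\eta=\eta_r+dr\wedge\zeta_r$ with forms $\eta_r$ and $\zeta_r$ on $Y$. As $\eta$ is bounded,
\[
|\eta_r|_{g_Y}\leq Cr^q,\qquad|\zeta_r|_{g_Y}\leq Cr^{q-1}.
\]
As $\eta$ is closed, $\beta_\varepsilon=\int_\varepsilon^r\zeta_t\,dt$ satisfies $d\beta_\varepsilon=\eta-\eta_\varepsilon$. Letting $\varepsilon\to0$, we obtain a form $\beta_0$ with $|\beta_0|_g\leq Cr$ and $d\beta_0=\eta$ in the sense of distributions. Let $f(r)$ be a cut-off function which equals $1$ near $r=0$ and $0$ near $r=1$. Put $\beta=f\beta_0$ and $\eta_c=\eta-d\beta$.

(3) Embed $\CP^N$ in a Euclidean space and pull $\omega_{\FS}$ back to a tubular neighbourhood. Then \eqref{eq.DS} reads $\omega=F^*\theta+d\beta$ with $\beta$ smooth and bounded. It follows that
\[
\omega^q=F^*(\theta^q)+d\Bigl(\beta\wedge\sum_{l=0}^{q-1}\omega^l\wedge(F^*\theta)^{q-1-l}\Bigr),
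\]
so $\omega^q$ is tame.

Now let $\ol X\setminus X$ be finite. By the Poincar\'e lemma we may change $\theta$ by an exact form so that it vanishes near $F(\ol X\setminus X)$. This changes $\beta$ by a bounded form. Then $F^*(\theta^q)$ has compact support in $X$ for $q\geq1$, and it can serve as $\eta_c$.
\end{proof}

\end{document}
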